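# Polynomial bounds for the torsion of elliptic curves over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an elliptic curve over a number field of degree $d$ has $O_\varepsilon(d^{9+\varepsilon})$ rational torsion points. This settles the conjecture that Merel's theorem holds with a bound polynomial in $d$. The main step is a height bound for points of low degree on $X_0(N)$.

## 1. Introduction

**Theorem 1.** *Let $\varepsilon>0$, and let $E$ be an elliptic curve over a number field $K$ of degree $d$. Every torsion point of $E(K)$ has order $\ll_\varepsilon d^{8+\varepsilon}$, and*
$$\#E(K)_{\rm tors}\ll_\varepsilon d^{9+\varepsilon}.$$

The proof is unconditional. It rests on the following result, where $h$ is the absolute logarithmic Weil height.

**Theorem 2.** *Let $\varepsilon>0$, and let $N$ be a multiple of $4$, large in terms of $\varepsilon$. Let $x=(E,C)\in Y_0(N)(\overline{\mathbb Q})$ be a non-CM point of degree $d\le N^{1/8-\varepsilon}$. Then at least one of the following holds.*

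*(a) $h(j(E))\ll_\varepsilon d^6N^{1+\varepsilon}$.*

*(b) For some $\sigma\in{\rm Gal}(\overline{\mathbb Q}/\mathbb Q)$ there is an isogeny $\phi:E^\sigma\to E/C$ of degree at most $8d$ with $\phi(C^\sigma)\subset E[N]/C$.*

We give one further application. It is the only result here that uses the Riemann hypothesis for Dirichlet $L$-functions, proved in 2026 by Alpöge with Claude (see [Ba]).

**Theorem 3.** *For each odd $d$, only finitely many primes are degrees of $K$-rational isogenies of non-CM elliptic curves over fields $K$ of degree $d$.*

### Previous results

Merel [Me] bounded $\#E(K)_{\rm tors}$ in terms of $d$; Yap [Y] recently gave a new proof. The best proved general bounds are exponential. They are $(1+3^{d/2})^2$ for points of prime order (Oesterlé, see [DKSS]) and $129(5^d-1)(3d)^6$ for points of prime power order (Parent [P1]).

A polynomial bound is conjectured, for example in [CCS]. It was known for restricted families, such as curves with integral $j$-invariant [HS], curves with rational $j$-invariant [CP], and a fixed geometric isogeny class [G].

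The closest predecessor of Theorem 2 is Parent's bound $O(p^5\log p)$ for quadratic points of $X_0(p)$ not lying over $X_0^+(p)(\mathbb Q)$. It assumes Brumer's conjecture [P2].

Theorem 3 answers the finiteness part of [BD, Question 1.1(2)] in odd degree. Banwait and Derickx treat certain signatures, and Turcas [T] treats all degrees assuming the Bombieri–Lang conjecture.

According to [T, §1.4], Alpöge announced on 7 December 2026, with proofs omitted, that the mod $p$ Galois image of a non-CM curve contains ${\rm SL}_2(\mathbb F_p)$ once $p\gg d^4$. That statement would contain Theorem 3 and improve our exponent for points of prime order. It concerns prime level only, whereas Theorem 1 bounds points of every order. We do not use it.

### Method

The proof of Theorem 3 uses Billerey's irreducibility criterion [Bi]. He multiplies the Frobenius data of an isogeny over all places above a rational prime. This gives a relation over $\mathbb Q$ which can be vacuous only in one self-dual case, and that case is impossible in odd degree.

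His integers are too large to give polynomial bounds. The proof of Theorem 2 involves a similar descent, for the moduli point: the sum of the conjugates of $x$ is a rational point of $J_0(N)$. Such a point satisfies a Hecke identity (§6). Expanding the identity in Néron–Tate pairings costs only $d^2$ pairs of conjugates, and the pairings are estimated in §§3–5. Again the only obstruction is a self-dual case, namely (b). In §9 we combine Theorem 2 with Billerey's criterion itself.

Several other ideas are borrowed. The use of rank zero quotients goes back to Mazur and Merel, and to Parent [P2] for height bounds. Proposition 3.2(ii) is a form of Mumford's gap principle. Section 4 adapts the method of Hwang and To [HT], used for modular curves by Bakker and Tsimerman [BT]. Section 8 uses Fourier averaging of local heights in the manner of Hindry and Silverman.

## 2. Notation

In §§2–7, $N$ is a large multiple of $4$. Write $X=X_0(N)$, $Y=Y_0(N)$ and $J=J_0(N)$. The group $\Gamma=\Gamma_0(N)/\{\pm1\}$ acts freely on the upper half-plane $\mathbb H$. Let $\psi$ be its index in ${\rm PSL}_2(\mathbb Z)$ and $\kappa$ the number of cusps. Then
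$$N\le\psi\le N^{1+o(1)},\qquad \kappa\le N^{1/2+o(1)},\qquad \deg K_X=\psi/6-\kappa .$$
Implied constants depend at most on $\varepsilon$, except in §9.

Put $h(x)=h(j(x))$. An isogeny of degree $n$ changes $h(j)$ by $O(\log 2n)$ [Pa].

Let $[x]$ be the class of $x-\infty$ in $J(\overline{\mathbb Q})\otimes\mathbb R$. By the Manin–Drinfeld theorem, $[c]=0$ for every cusp $c$. Write $\langle x,y\rangle$ for the Néron–Tate pairing of $[x]$ and $[y]$, normalized to be minus the arithmetic intersection pairing on divisors of degree zero.

Sums over places $v$ are taken over a sufficiently large number field $L$, with weights $n_v=[L_v:\mathbb Q_v]/[L:\mathbb Q]$. The symbol $O_v(B)$ means $O(B)$ at infinite places and $0$ at finite places.

At finite places we use standard potential theory on Berkovich curves [Th]. At every place, $dd^c$ is normalized by $dd^c\log|f|=\delta_{{\rm div}f}$.

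## 3. The Néron–Tate pairing and the cusps

Let $c$ be a cusp of width $w_c$. Let $q_c$ be a local parameter at $c$ whose $w_c$-th power is the Tate parameter. Its differential at $c$ is algebraic and is determined up to a root of unity.

Put $r_v=1$ for finite $v$ and $r_v=e^{-4\pi}$ for infinite $v$. By Tate or complex uniformization, $q_c$ identifies a neighbourhood $U_{c,v}$ of $c$ with the disc $|q_c|_v<r_v$. These neighbourhoods are disjoint. For finite $v$, including $v\mid N$, their union is $\{|j|_v>1\}$. For infinite $v$, the coordinate extends to an embedded disc of radius $e^{-2\pi}$.

Set $\lambda_{c,v}=\log(r_v/|q_c|_v)$ on $U_{c,v}$ and $\lambda_{c,v}=0$ elsewhere. Put $\lambda_c=\sum_vn_v\lambda_{c,v}$. Since $\sum_cw_c\lambda_{c,v}=\log^+|j|_v+O_v(N)$, we have
$$\sum_cw_c\lambda_c(x)=h(x)+O(N).\tag{1}$$

We have $dd^c\lambda_{c,v}=\mu_{c,v}-\delta_c$. Here $\mu_{c,v}$ is the uniform probability measure on the boundary circle of $U_{c,v}$, or the Dirac mass at its Berkovich boundary point.

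Let $g_{c,v}(x,y)$ be the symmetric Green function defined by
$$dd^c_xg_{c,v}(x,y)=\mu_{c,v}-\delta_y,\qquad \int g_{c,v}(x,y)\,d\mu_{c,v}(x)=0.$$
Then $g_{c,v}(x,c)=\lambda_{c,v}(x)$. Put $g_c=\sum_vn_vg_{c,v}$.

Decompose the pairing of $x-c$ and $y-c$ into Néron's local symbols, regularized at $c$ by $dq_c$ as in [Gr]. The regularized value of $g_{c,v}(c,c)$ is $\log r_v$. Hence, for distinct points $x,y\ne c$,
$$\langle x,y\rangle=\lambda_c(x)+\lambda_c(y)-g_c(x,y)+4\pi.\tag{2}$$

**Lemma 3.1.** *For all cusps $c,c'$ and all $x\neq y$,*
$$g_{c,v}(x,y)\ge\min\bigl(\lambda_{c',v}(x),\lambda_{c',v}(y)\bigr)-O_v(1).$$

*Proof.* Put $u=g_{c,v}(\cdot,y)$. We first show that $u\ge-O_v(1)$. The function $u$ is superharmonic off the support of $\mu_{c,v}$, so it attains its minimum at a point $x_0$ of that support. For finite $v$ the normalization gives $u(x_0)=0$.

For infinite $v$, the function
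$$s=u-u(x_0)+\log\frac{e^{-2\pi}}{\max(|q_c|,r_v)}$$
is nonnegative and superharmonic on $|q_c|<e^{-2\pi}$. Its Riesz mass is at most $1$, and $s(x_0)=2\pi$. By the Poisson formula, its mean on $|q_c|=2r_v$ is at most $3s(x_0)$. By Jensen's formula, its mean on $|q_c|=r_v$ is then at most $6\pi+\log2$. This last mean equals $2\pi-u(x_0)$, so $u(x_0)\ge-O(1)$.

It remains to treat $x,y\in U_{c',v}$. By the minimum principle, $u+O_v(1)$ dominates the Green function of this disc with pole $y$. At $x$, that Green function is at least $\min(\lambda_{c',v}(x),\lambda_{c',v}(y))-O_v(1)$. ∎

**Proposition 3.2.** *For distinct $x,y\in Y(\overline{\mathbb Q})$ and every cusp $c$:*

*(i) $\lambda_c(x)=h(x)/\psi+O(1)$;*

*(ii) $\langle x,y\rangle\le(h(x)+h(y))/\psi+O(1)$;*

*(iii) $\langle x,x\rangle\ge h(x)/7-O(\psi)$.*

*Proof.* Apply (2) to $x$ and a cusp $c'\ne c$. Since $[c']=0$, Lemma 3.1 gives
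$$\lambda_c(x)=g_c(x,c')-4\pi\ge\lambda_{c'}(x)-O(1).$$
Thus all the $\lambda_c(x)$ agree up to $O(1)$. Now (1) and $\sum w_c=\psi$ give (i). Part (ii) follows from (2), (i) and $g_c\ge-O(1)$.

For (iii), use the map $X\to X_0(4)\cong\mathbb P^1$. It has degree $\psi/6$ and is unramified outside the three cusps of $X_0(4)$. The fibre $\mathcal F$ through $x$ consists of $\psi/6$ distinct points with the same $j$-invariant. It is linearly equivalent to a cuspidal divisor. Therefore, by (2) and (i),
$$\langle x,x\rangle=-\sum_{y\in\mathcal F\setminus\{x\}}\langle x,y\rangle\ge\sum_{y\in\mathcal F\setminus\{x\}}g_\infty(x,y)-\frac{h(x)}3-O(\psi).$$
Let $e_c$ be the ramification index at $c$, so that $\sum e_c=\psi/2$. If $x\in U_{c,v}$, then $e_c-1$ other points of $\mathcal F$ lie in $U_{c,v}$ and have the same value of $|q_c|_v$. By Lemma 3.1, the last sum is at least
$$\sum_c(e_c-1)\lambda_c(x)-O(\psi)=\Bigl(\frac12-\frac\kappa\psi\Bigr)h(x)-O(\psi).$$
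Since $\kappa/\psi\to0$, this proves (iii). ∎

## 4. A nef class on $X\times X$

Let $S=X\times X$ over $\mathbb C$, with diagonal $\Delta$ and projections $p_1,p_2$.

**Proposition 4.1.** *If $1\le m\le N^{1/4-\varepsilon}$ and $N$ is large, then $K_S-m\Delta$ is nef.*

*Proof.* Put $\delta=1/(24m)$ and define $R$ by $\cosh(R/2)=1/\delta$, so that $e^R\le4\delta^{-2}$. Let $\alpha$ be hyperbolic area. In this proof $U_c,\lambda_c,\mu_c$ denote the objects of §3 at the complex place.

**Step 1: a function on $\mathbb H\times\mathbb H$.** Put $\rho=2\log\cosh({\rm dist}(z,z')/2)$ and $u=e^{-\rho}$. In the disc model,
$$\rho=\log\frac{|1-z\bar z'|^2}{(1-|z|^2)(1-|z'|^2)}.$$
By invariance it suffices to compute at $(0,t)$ with $0<t<1$. In the coordinates $\xi=dz$ and $\xi'=dz'/(1-t^2)$, we have $|\partial\rho|^2=(1-u)|\xi-\xi'|^2$. The complex Hessian of $\rho$ is $|\xi|^2+|\xi'|^2-2u\,{\rm Re}\,\xi\bar\xi'$. So the complex Hessian of a function $b(\rho)$ is
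$$\tfrac12(1-u)b'\,|\xi+\xi'|^2+\Bigl(\tfrac12(1+u)b'+(1-u)b''\Bigr)|\xi-\xi'|^2.$$
Choose $b'=\max(\sqrt u-\delta,0)/(1-u)$, with $b=0$ for large $\rho$. Where $\sqrt u>\delta$, the first coefficient is positive and the second equals $-\delta/2$.

Let $f=b(\rho)/(2-2\delta)$. Then $f\le0$, and $f=0$ when ${\rm dist}\ge R$. Uniformly in $\delta$,
$$f=\log\min(1,{\rm dist})+O(1).$$
As $f$ is $C^1$ with locally Lipschitz derivative off the diagonal, we obtain
$$dd^cf\ge[\text{diagonal}]-\delta\,\mathbf 1_{{\rm dist}<R}\,(p_1^*\alpha+p_2^*\alpha).$$

Define $\Phi(z,z')=\sum_{\gamma\in\Gamma}f(z,\gamma z')$ on $Y\times Y$. Put
$$n(z)=\#\{\gamma\in\Gamma:{\rm dist}(z,\gamma z)<2R\}.$$
By the triangle inequality, the number of nonzero terms of $\Phi(z,z')$ is at most $\min(n(z),n(z'))$.

**Step 2: modification at the cusps.** Let $\Lambda(x,x')=\sum_c\min(\lambda_c(x),\lambda_c(x'))$. Each term of $-\Lambda$ is a maximum of two functions, so
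$$dd^c(-\Lambda)\ge-\sum_c(p_1^*\mu_c+p_2^*\mu_c).$$
On $U_c\times U_c$ write $q=e^{2\pi iz}$ and $q'=e^{2\pi iz'}$ for the two cusp coordinates. We claim that
$$\Phi\le\log|q-q'|+\Lambda+O(1),\tag{3}$$
$$\Phi\ge\log|q-q'|-O(\delta^{-2})\quad\text{if }\Lambda\le1.\tag{4}$$

For (3), choose $|{\rm Re}(z-z')|\le1/2$ and keep only the term $f(z,z')$. Then use ${\rm dist}(z,z')\le|z-z'|$ and $|q-q'|\gg e^{-\Lambda}\min(1,|z-z'|)$.

For (4), one of the points, say $z$, has $2<{\rm Im}\,z<3$. Its orbit is $2r_0$-separated for a small absolute constant $r_0>0$. So $\Phi$ has $O(e^R)$ nonzero terms. At most one of them comes from a distance below $r_0$, and that distance is $\gg|q-q'|$. The other terms are $O(1)$.

Put $\Phi_1=\Phi-2\Lambda$ and $\Phi_2=\log|q-q'|-A$, where $A$ is a large constant multiple of $\delta^{-2}$. On $U_c\times U_c$, (3) and (4) give $\Phi_1\ge\Phi_2$ when $\Lambda\le1$, and $\Phi_1\le\Phi_2$ when $\Lambda\ge A$. Define $\Psi=\max(\Phi_1,\Phi_2)$ on each $U_c\times U_c$, and $\Psi=\Phi_1$ elsewhere.

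Let $Y'\subset Y$ be the compact set where every $\lambda_c\le e^R(A+14)$. If $\Lambda<A+1$ and $\Phi$ has a nonzero term, then both points lie in $Y'$. Indeed, moving a distance at most $R$ changes imaginary parts by a factor at most $e^R$. Hence, with
$$\theta=\delta\,n\,\mathbf 1_{Y'}\,\alpha+2\sum_c\mu_c,$$
we have
$$dd^c\Psi\ge[\Delta]-p_1^*\theta-p_2^*\theta\tag{5}$$
on $Y\times Y$. Near $(c,c)$ we have $\Psi=\Phi_2$, and near every other boundary point $\Psi$ is bounded above. So (5) extends to $S$.

The measure $\theta$ has continuous local potentials. Let $D\ne\Delta$ be an irreducible curve with positive degrees $a_1,a_2$ over the two factors. Pulling (5) back to the normalization of $D$ and integrating gives
$$D\cdot\Delta\le(a_1+a_2)\,\theta(X).\tag{6}$$

**Step 3: the mass of $\theta$.** We show that $\int_{Y'}n\,\alpha\le2\psi$. The identity element contributes at most $\pi\psi/3$.

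Unfold the parabolic elements at their cusps. A translation by $k\neq0$ contributes only where $|k|<e^R\,{\rm Im}\,z$. The total is therefore
$$\ll\kappa\,e^R\log(2/\delta)=o(\psi).$$

For hyperbolic elements, unfold to the standard fundamental domain of ${\rm PSL}_2(\mathbb Z)$. Their contribution is $\ll\sum_\gamma{\rm Fix}(\gamma)$. Here $\gamma$ runs over the hyperbolic elements of ${\rm SL}_2(\mathbb Z)$ that move some point of that domain by less than $2R$, and ${\rm Fix}$ counts fixed points on $\mathbb P^1(\mathbb Z/N)$.

The diagonal entries of such a $\gamma$ are $O(e^R)$. They determine the product of the off-diagonal entries, which is nonzero. By the divisor bound, each trace $t$ occurs at most $e^RN^{o(1)}$ times. Moreover,
$${\rm Fix}(\gamma)\le3^{\omega(N)}\max\{s:\ s\mid N,\ s^2\mid t^2-4\},\tag{7}$$
where $\omega(N)$ is the number of prime factors of $N$.

To check (7), work modulo $p^e\,\|\,N$. The fixed points are the zeros of a binary quadratic form of discriminant $t^2-4$. Let its content have valuation $k$. There are at most $\frac32p^e$ points in all, which suffices if $k\ge e$.

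If $k<e$, divide by $p^k$ and change variables so that the leading coefficient is a unit. Let $l$ be the valuation of the new discriminant. A zero modulo $p^{e-k}$ differs from one of the two roots by an element of valuation at least $e-k-l/2$. This gives at most $2p^{k+\lfloor l/2\rfloor}$ zeros modulo $p^e$, and (7) follows.

The congruence $t^2\equiv4\pmod{s^2}$ has $O(2^{\omega(s)})$ solutions. So the hyperbolic contribution is at most
$$e^RN^{o(1)}\sum_{s\mid N,\ s\ll e^R}s\,(e^R/s^2+1)\le e^{2R}N^{o(1)}=o(\psi).$$

Consequently
$$\theta(X)\le2\delta\psi+2\kappa\le\frac{\psi}{8m}\le\frac{\deg K_X}{m}.$$
By (6), $(K_S-m\Delta)\cdot D\ge0$. The same inequality is clear for the fibres and for $\Delta$. ∎

**Corollary 4.2.** *Let $m$ be an integer as above, and let $x\ne y$ be points of $Y(\mathbb C)$. Some element of $S_{12}(\Gamma_0(N))^{\otimes2}$ vanishes to order at least $m$ along $\Delta$ and is nonzero at $(x,y)$.*

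*Proof.* The class $\mathcal L=5K_S-m\Delta$ is the sum of $4K_S$ and a nef class. So $\mathcal L^2\ge5$, and $\mathcal L\cdot D\ge2$ for every curve $D$. By Reider's theorem [R], these conditions imply that $K_S+\mathcal L=6K_S-m\Delta$ has no base points. Finally, sections of $6K_X$ are cusp forms of weight $12$. ∎

## 5. A lower bound for the pairing

**Proposition 5.1.** *For integers $1\le m\le N^{1/4-\varepsilon}$ and distinct $x,y\in Y(\overline{\mathbb Q})$,*
$$\langle x,y\rangle\ge-\frac{h(x)+h(y)+O(m^3\psi\log N)}m.$$

*Proof.* **An auxiliary function.** The space $S_{12}(\Gamma_0(N))$ has dimension at most $\psi$. By the valence formula, it is spanned by the forms
$$\sum_{f\text{ newform of level }N'}a_k(f)f(ez),\qquad N'e\mid N,\quad k\le\psi .$$
So it has a basis $(f_i)$ with integer coefficients satisfying $|a_n(f_i)|\le(Nn)^{O(1)}$.

Consider $G(z,z')=\sum c_{ij}f_i(z)f_j(z')$. If $G$ vanishes to order $k$ along $\Delta$, then $(\partial_z^kG)(z,z)$ is a modular form of weight $24+2k$. By induction and the valence formula, vanishing to order $m$ is equivalent to
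$$\sum_{i,j}c_{ij}\sum_{r+s=n}r^ka_r(f_i)a_s(f_j)=0\qquad(0\le k<m,\ n\le(m+2)\psi).$$
These are $O(m^2\psi)$ equations with integer coefficients of size $N^{O(m)}$. By Cramer's rule, the solution space is spanned by integer vectors with entries of size $\exp O(m^3\psi\log N)$. By Corollary 4.2, one of these vectors gives a $G$ that is nonzero at $(x,y)$.

Divide this $G$ by the discriminant modular form in each variable. We obtain a rational function $F$ on $X\times X$, defined over $\mathbb Q$, with $F(x,y)\ne0$. In each variable it is regular at $\infty$, and its poles are bounded by $W=\sum w_c\,c$. Its expansion at $(\infty,\infty)$ lies in $\mathbb Z[[q,q']]$. Thus
$$\log\sup_{U_{\infty,v}\times U_{\infty,v}}|F|_v\le O_v(m^3\psi\log N).$$

**The product formula.** Write $g_v=g_{\infty,v}$. Let $f\ne0$ be a rational function on $X$ over $\mathbb C_v$, regular at $\infty$, with ${\rm div}f\ge ky-W$ and $k\geq 0$. By Lemma 3.1,
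$$\begin{aligned}\log|f(x)|_v&=\int\log|f|_v\,d\mu_{\infty,v}-g_v(x,{\rm div}f)\\&\le\log\sup_{U_{\infty,v}}|f|_v+g_v(x,W)-k\,g_v(x,y)+O_v(\psi).\end{aligned}$$
Apply this to $F(\cdot,y)$ with $k=m$. Then apply it at the point $y$, with $k=0$, to each nonzero $F(x',\cdot)$ with $x'\in U_{\infty,v}(\mathbb C_v)$. The result is
$$\log|F(x,y)|_v+m\,g_v(x,y)\le g_v(x,W)+g_v(y,W)+O_v(m^3\psi\log N).$$

By (2) and Proposition 3.2(i), $g_\infty(x,W)=h(x)+O(\psi)$. Summing over $v$ and using the product formula gives
$$m\,g_\infty(x,y)\le h(x)+h(y)+O(m^3\psi\log N).$$
Finally, (2) gives $\langle x,y\rangle\ge-g_\infty(x,y)$. ∎

## 6. A Hecke identity on $J(\mathbb Q)$

Let $\mathcal R$ be the ring of integer $2\times2$ matrices whose lower left entry is divisible by $N$. Let $\mathcal R_n$ be its subset of determinant $n$. Define the effective correspondence
$$B_n(z)=\sum_{\gamma\in\Gamma_0(N)\backslash\mathcal R_n}\gamma z.$$
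Thus $B_1$ is the identity. The Fricke involution $w$ normalizes $\mathcal R_n$, so it commutes with $B_n$.

Write $\gamma\in\mathcal R_n$ as $\gamma_0\left(\begin{smallmatrix}a&b\\0&n/a\end{smallmatrix}\right)$, with $\gamma_0\in{\rm SL}_2(\mathbb Z)$, $a>0$ and $0\le b<n/a$. Membership in $\mathcal R$ means that $\gamma_0\in\Gamma_0(N/k)$, where $k=(a,N)$. Hence
$$\deg B_n=\sum_{a\mid n}\frac na\,[\Gamma_0(N/(a,N)):\Gamma_0(N)]\ll_\varepsilon n^{1+\varepsilon}.\tag{8}$$
For $f\in S_2(\Gamma_0(N))$, the same decomposition gives
$$(f|B_n)(z)=\sum_{k\mid(n,N)}k\,(f_k|T_{n/k})(kz).\tag{9}$$
Here $f_k$ is the trace of $f$ to level $N/k$, and $T_{n/k}$ is the usual Hecke operator of that level. In particular, $B_n$ defines a $\mathbb Q$-endomorphism of $J$ that commutes with $T_\ell$ for every prime $\ell\nmid N$.

**Proposition 6.1.** *For every $Z>0$, the following identity holds on $J(\mathbb Q)\otimes\mathbb R$:*
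$$\sum_{n\ge1}\frac{e^{-2\pi n/Z}}nB_n=\sum_{n\ge1}\frac{e^{-2\pi nZ/N}}nB_nw.$$

*Proof.* Put $\Theta_f(z,\tau)=\sum_n(f|B_n)(z)e^{2\pi in\tau}$. At any level, the coefficient $a_r(f|T_n)$ is symmetric in $r$ and $n$. By (9), so is $a_r(f|B_n)$. Thus $\Theta_f(z,\tau)=\Theta_f(\tau,z)$.

Applying $w$ in the first variable turns $\Theta_f$ into $\Theta_{f|w}$. By symmetry the same holds in the second variable, so
$$\Theta_f(z,i/(Nt))=-Nt^2\,\Theta_{f|w}(z,it).$$
Let $\Omega\in{\rm End}_{\mathbb Q}(J)\otimes\mathbb R$ be the left side of the proposed identity minus the right side. Splitting the integral below at $t=1/Z$ gives
$$(f|\Omega)(z)=2\pi\int_0^\infty\Theta_f(z,it)\,dt.\tag{10}$$

Let $f_0$ be a newform of level $N'\mid N$, and let $V$ be the span of the forms $f_0(ez)$ with $e\mid N/N'$. This is a full common eigenspace of the $T_\ell$ with $\ell\nmid N$, so every $B_n$ preserves it. For $f\in V$, the function $\Theta_f$ therefore lies in $V$ in the first variable. By symmetry it does so in the second. If $L(f_0,1)=0$, then (10) shows that $\Omega$ kills $V$.

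By Kolyvagin–Logachev [KL], the simple factor of $J$ attached to $f_0$ has finitely many rational points if $L(f_0,1)\ne0$. Let $J'$ be the sum of the $\mathbb Q$-simple abelian subvarieties of $J$ of positive rank. It is stable under ${\rm End}_{\mathbb Q}(J)$, and every newform belonging to it has vanishing central value.

So $\Omega$ kills the cotangent space of $J'$, on which ${\rm End}_{\mathbb Q}(J')\otimes\mathbb R$ acts faithfully. Hence $\Omega$ kills $J'(\mathbb Q)\otimes\mathbb R=J(\mathbb Q)\otimes\mathbb R$. ∎

## 7. Proof of Theorem 2

Suppose that (b) fails. Let $x_1,\dots,x_d$ be the conjugates of $x$. Put
$$h=h(x),\quad H=\langle x,x\rangle\ge0,\quad\eta=\varepsilon/20,\quad Z=dN^{3\eta},\quad m=\lceil d^2N^{6\eta}\rceil.$$
For large $N$ we have $10\le Z\le N$ and $m\le N^{1/4-\varepsilon}$.

Apply Proposition 6.1 to the rational class $\sum_j[x_j]$ and pair with the same class:
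$$\sum_n\frac{e^{-2\pi n/Z}}n\sum_{i,j}\sum_{y\in B_nx_j}\langle x_i,y\rangle=\sum_n\frac{e^{-2\pi nZ/N}}n\sum_{i,j}\sum_{y\in B_nwx_j}\langle x_i,y\rangle.\tag{11}$$
Points are counted with multiplicity, and each satisfies $h(y)\le h+O(\log nN)$. By (8), for $1\le T\le N$,
$$\sum_n\frac{e^{-2\pi n/T}}n\,\deg B_n\,\log(nN)\ll TN^\eta.\tag{12}$$

**The left side of (11).** Terms with $y=x_i$ are nonnegative, and those with $n=1$ contribute at least $dH/2$. Proposition 5.1 applies to all terms with $y\ne x_i$. By (12), the left side is at least
$$\frac{dH}2-O\Bigl(\frac{d^2ZN^\eta}m(h+m^3\psi)\Bigr)\ge\frac{dH}2-O\bigl(dN^{-2\eta}(h+m^3\psi)\bigr).$$

**The right side of (11).** First consider the terms with $y=x_i$. Fix $i,j$, and choose lifts $z,z'\in\mathbb H$ of $wx_j$ and $x_i$. The multiplicity of $x_i$ in $B_nwx_j$ is the number of $\gamma\in\mathcal R_n/\{\pm1\}$ with $\gamma z=z'$.

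Since $z$ is not quadratic, all these matrices, as $n$ varies, are integer multiples of one matrix in $\mathcal R$. Let its determinant be $n_0$. It gives an isogeny of degree $n_0$ from the curve of $x_i$ to the curve of $wx_j$, carrying the first marked subgroup into the second. Since $w(E,C)=(E/C,E[N]/C)$ and (b) fails, $n_0>8d$.

The terms with $y=x_i$ therefore total at most $d^2\zeta(2)H/(8d)\le dH/4$. Proposition 3.2(ii) applies to all the others. By (12), the right side is at most
$$\frac{dH}4+O\Bigl(\frac{d^2N^\eta}Z(h+\psi)\Bigr)=\frac{dH}4+O\bigl(dN^{-2\eta}(h+\psi)\bigr).$$

Comparing the two sides gives $H\ll N^{-2\eta}(h+m^3\psi)$. By Proposition 3.2(iii), $H\ge h/7-O(\psi)$. For large $N$ it follows that
$$h\ll m^3\psi\ll d^6N^{1+\varepsilon}.\qquad∎$$

## 8. Torsion

**Proposition 8.1.** *There is an absolute constant $C_0$ with the following property. Let $E/K$ be non-CM, with $[K:\mathbb Q]=d$. If $P\in E(K)$ has order $M\ge C_0d^6$, then $h(j(E))\gg M^2/d$.*

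*Proof.* At each place $v$ of $K$ that is infinite or has $|j|_v>1$, write $E(\mathbb C_v)=\mathbb C_v^*/q_v^{\mathbb Z}$. At infinite places take $q_v=e^{2\pi i\tau_v}$ with $\tau_v$ in the standard fundamental domain. Let $u_v$ represent $P$, and put
$$L_v=-\log|q_v|_v,\qquad t_v=\frac{\log|u_v|_v}{\log|q_v|_v}\in\tfrac1M\mathbb Z/\mathbb Z.$$
At the other places put $L_v=t_v=0$. The measure $\nu=\sum_vn_vL_v\delta_{t_v}$ has total mass $h(j(E))+O(1)$. Write this mass as $AM$.

Let $\beta(t)=\sum_{n\ne0}e^{2\pi int}/(2\pi^2n^2)$ be the periodic second Bernoulli function. For $k\not\equiv0\pmod M$, the Néron local height of $kP$ is
$$\tfrac12\beta(kt_v)L_v+R_v(k),$$
with a remainder given explicitly in [S, Chapter VI]. We claim that
$$\sum_{k=1}^{M-1}\sum_vn_v|R_v(k)|\ll M.\tag{13}$$

At a finite place the remainder is nonnegative at every point. By the distribution relation, the local heights of all nonzero points of $E[M]$ sum to $-\log|M|_v$. Their Bernoulli terms sum to zero. So the finite places contribute at most $\log M$ to (13).

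At an infinite place, $R_v(k)=\log^+(1/\rho_k)+O(1)$, where $\rho_k$ is the distance from $kP$ to $0$ in $\mathbb C/(\mathbb Z+\tau_v\mathbb Z)$. Suppose some $\rho_k\le\rho\le1$. Then the multiples of $kP$ include $\gg1/\rho$ points at mutual distances greater than $2\rho$. Translating by these points shows that $\#\{k:\rho_k\le\rho\}\ll\rho M$. Integrating against $d\rho/\rho$ proves (13).

The global height of $kP$ is zero. Taking the Fourier transform in $k$ and using (13), we obtain, for every $s\in\frac1M\mathbb Z/\mathbb Z$,
$$\sum_{n\ne0}\frac{\nu\{t:nt=s\}}{2\pi^2n^2}=\frac1M\sum_{k=0}^{M-1}e^{-2\pi iks}\int\beta(kt)\,d\nu(t)=\frac A6+O(1).\tag{14}$$
In particular, every atom of $\nu$ has mass $O(A+1)$.

Let $v$ be finite with $L_v>0$, and let $M_v$ be the order of $t_v$. Tate uniformization is defined over an extension of $K_v$ of degree at most $2$. So $M_v\le2|{\rm ord}_vj|$, and
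$$M_v\ll d\,n_vL_v\ll d(A+1).\tag{15}$$
If some $M_v$ equals $M$, this gives $A\gg M/d$, as required.

Otherwise, sum (14) over the $\varphi(M)$ elements $s$ of exact order $M$. Only infinite places contribute on the left, and there are at most $d$ of them. Hence
$$\varphi(M)\bigl(A/6-O(1)\bigr)\le O(d(A+1)),$$
so $A\ll1$. By (15), $\nu$ now has $O(d^2)$ atoms, each of mass $O(1)$. Thus $h(j(E))\ll d^2$.

Since $E$ is non-CM, the least degree of an isogeny $E\to E/\langle P\rangle$ is $M$. The isogeny theorem [GR, Théorème 1.4] gives
$$M\le10^{13}d^2\max(h_F(E),\log d,1)^2,$$
where the stable Faltings height satisfies $h_F(E)\le h(j(E))/12+O(1)$. So $M\ll d^6$, a contradiction when $C_0$ is large. ∎

**Proof of Theorem 1.** If $E$ has CM, then $j(E)$ is integral and $\#E(K)_{\rm tors}\ll d\log2d$ by [HS]. So assume that $E$ is non-CM.

Suppose $P\in E(K)$ has order $M\ge C_1d^{8+\varepsilon}$, with $C_1$ large in terms of $\varepsilon$. Put $N=4M$ and choose a cyclic subgroup $C$ of order $N$ containing $P$. There are at most six choices, so $C$ is defined over a field $K'\supset K$ of degree at most $6d$. Theorem 2 applies to $(E,C)$ with a sufficiently small $\varepsilon'=\varepsilon'(\varepsilon)$.

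In case (a), Proposition 8.1 gives $M^2/d\ll d^6M^{1+\varepsilon'}$. This contradicts the size of $M$.

In case (b), let $L=K'\sigma(K')$, which has degree at most $36d^2$. The point $\phi(P^\sigma)\in E[N]/C$ has order $M'\mid M$, with $M'\ge M/(48d)$. Since ${\rm Hom}(E^\sigma,E/C)$ has rank one, ${\rm Gal}(\overline{\mathbb Q}/L)$ acts on $\phi$ by signs. It therefore acts on $\phi(P^\sigma)$ by signs.

Its character on $C$ is trivial modulo $M$. By the Weil pairing, it acts on the $M$-torsion of $E[N]/C$ by the cyclotomic character. That character is therefore $\pm1$ modulo $M'$ on ${\rm Gal}(\overline{\mathbb Q}/L)$. So $\varphi(M')\le72d^2$ and $M\ll d^{3+\varepsilon}$, again a contradiction.

This proves the bound for the order of a point. Finally, write $E(K)_{\rm tors}\cong\mathbb Z/M_1\times\mathbb Z/M_2$ with $M_1\mid M_2$. The Weil pairing gives $\varphi(M_1)\le d$, and the bound for the whole group follows. ∎

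## 9. Isogenies in odd degree

We prove Theorem 3. Constants may now depend on the odd integer $d$. Let $E/K$ be non-CM, with a $K$-rational subgroup $C_p$ of large prime order $p$. Add a cyclic subgroup of order $4$ and apply Theorem 2 with $N=4p$.

**Case (b) is impossible.** Call two points of $Y_0(p)$ equivalent if an isogeny of degree prime to $p$ carries one marked subgroup to the other. The Galois orbit of the class of $(E,C_p)$ has size dividing $d$, hence odd.

The Fricke involution $w_p$ acts on classes and commutes with Galois. In case (b), $\deg\phi\le48d<p$, so $w_p$ preserves this orbit and must fix a class in it. This produces an endomorphism whose degree is exactly divisible by $p$, which is impossible without CM.

Thus $h(j(E))+h(j(E/C_p))\ll p^{1+\varepsilon}$. At a place of potentially multiplicative reduction, the valuations of these two $j$-invariants are negative integers with ratio $p^{\pm1}$. Each such place contributes $\gg p$ to the sum of the heights. So there are only $O(p^\varepsilon)$ such places.

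**Billerey's criterion.** Let $\chi$ be the Galois character on $C_p$. Its twelfth power is unramified outside $p$. There is an integer $0\le t\le12d$ such that, for every prime $\ell\ne p$,
$$\prod_{\mathfrak q\mid\ell}\chi({\rm Frob}_{\mathfrak q})^{12e_{\mathfrak q}}\equiv\ell^t\pmod p,$$
where $e_{\mathfrak q}$ is the ramification index. This is the reciprocity formula of [Bi], in the general form [BD, Proposition 2.1].

Put $c=1/(13d\,2^d)$. Let $5\le\ell\le p^c$ be a prime above which $E$ has potentially good reduction at every place. By [ST], a Frobenius element at $\mathfrak q\mid\ell$ has characteristic polynomial $T^2-a_{\mathfrak q}T+\ell^{f_{\mathfrak q}}\in\mathbb Z[T]$, with $a_{\mathfrak q}^2\le4\ell^{f_{\mathfrak q}}$. Choose a root $b_{\mathfrak q}$ that reduces to $\chi({\rm Frob}_{\mathfrak q})$ modulo a fixed prime of $\overline{\mathbb Q}$ above $p$.

The algebraic integer $\prod b_{\mathfrak q}^{12e_{\mathfrak q}}-\ell^t$ has norm divisible by $p$. That norm is at most $(2\ell^{12d})^{2^d}<p$ in absolute value, so the integer is zero. Comparing absolute values gives $t=6d$. For a valuation with $v(\ell)=1$, we then have
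$$\sum_{\mathfrak q\mid\ell}e_{\mathfrak q}\,v(b_{\mathfrak q})=d/2\notin\mathbb Z.$$
So some $v(b_{\mathfrak q})$ is not an integer. The Newton polygon shows that $f_{\mathfrak q}$ is odd and that $\ell^{(f_{\mathfrak q}+1)/2}$ divides $a_{\mathfrak q}$. Since $\ell\ge5$, this forces $a_{\mathfrak q}=0$. Hence $-\ell$ is a square modulo $p$.

Take $\varepsilon=c/2$. We have shown that $\left(\frac{-\ell}p\right)=1$ for all but $O(p^{c/2})$ primes $\ell\le p^c$. The Riemann hypothesis for Dirichlet $L$-functions [Ba, Theorem 1.1] gives
$$\sum_{\ell\le p^c}\Bigl(\frac{-\ell}p\Bigr)\log\ell\ll p^{c/2}\log^2p.$$
For large $p$ these two statements contradict the prime number theorem. ∎
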